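# Boundedness of complements for log canonical pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Shokurov's conjecture on the boundedness of complements for log canonical pairs with DCC coefficients, in every dimension and with no Fano type hypothesis. For coefficients in $\frac1p\mathbb Z$, the bound depends only on $p$ and the coregularity, not on the dimension. The method also gives effective log Iitaka fibrations and the DCC for Iitaka volumes with real DCC coefficients. It extends Hashizume's effective Iitaka fibration theorem from dlt to lc pairs. The proofs use two theorems from 2026 preprints, stated in §1.3.

## 1. Introduction

We work over $\mathbb C$. Let $\pi:X\to U$ be a contraction of normal quasi-projective varieties, $z\in U$ a point, and $B$ a boundary on $X$. The following conditions are imposed over a neighbourhood of $z$.

- An *$\mathbb R$-complement* of $(X,B)$ is a divisor $\Delta\ge B$ with $(X,\Delta)$ lc and $K_X+\Delta\sim_{\mathbb R}0$.
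- An *$n$-complement* is a divisor $B^+$ with $(X,B^+)$ lc, $n(K_X+B^+)\sim0$, and $nB^+\ge n\lfloor B\rfloor+\lfloor (n+1)\{B\}\rfloor$.

Shokurov conjectured that a pair with an $\mathbb R$-complement has an $n$-complement with $n$ bounded [Sho00, Sho20]. We use the formulation for DCC coefficients in [CHL23, Conjecture 1.3].

### 1.1. Previous results

The conjecture was known in the following cases.

- $X$ is of Fano type over $U$. This is due to Birkar [Bir19], with general coefficients in [HLS, Sho20].
- $\dim X\le3$. See Shokurov [Sho00], Xu [Xu19] and Filipazzi–Moraga–Xu [FMX], together with [HLS].
- $(X,B)$ is projective and dlt, has hyperstandard coefficients, and $-(K_X+B)$ is nef and log big. This is Hashizume's theorem [Has22, Theorem 5.4].

There were also conditional results. Chen–Han–Liu [CHL23] treated nef $-K_X$ with a klt complement, assuming good minimal models and bounds on two invariants of a fibre. For Fano type varieties, Figueroa–Filipazzi–Moraga–Peng [FFMP] bounded complements in terms of coregularity, assuming the index conjecture and boundedness of B-representations.

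In 2026, preprints of OpenAI established log abundance [OAIa] and the index conjecture [OAIb, OAIc]. They also established effective log Iitaka fibrations and bounded moduli denominators for finite rational coefficient sets [OAId]. The index conjecture is the case $U=\mathrm{pt}$, $K_X+B\equiv0$ of the complement conjecture.

### 1.2. New results

**Theorem A.** Let $d\ge1$ and let $\Gamma\subset[0,1]$ be a DCC set. There is $n=n(d,\Gamma)$ with the following property. If $\dim X=d$, the coefficients of $B$ lie in $\Gamma$, and $(X,B)$ has an $\mathbb R$-complement over $z$, then it has an $n$-complement $B^+$ over $z$. If $\overline\Gamma\subset\mathbb Q$, one can take $B^+\ge B$.

A *stratum* of a dlt pair is an lc centre or the variety itself. We say that $\Delta$ has *coregularity at most $c$* over a closed point $z$ if a $\mathbb Q$-factorial dlt model of $(X,\Delta)$ has a stratum of dimension at most $c$ inside the fibre over $z$.

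**Theorem B.** Let $c\ge0$ and $p\ge1$. There is $n=n(c,p)$, independent of $\dim X$, with the following property. Suppose $pB$ is integral and $(X,B)$ has an $\mathbb R$-complement $\Delta$ of coregularity at most $c$ over $z$. Then $(X,B)$ has an $n$-complement $B^+\ge B$ over $z$. Over a neighbourhood of $z$, every lc place of $(X,\Delta)$ is an lc place of $(X,B^+)$.

For a divisor $D$ of Iitaka dimension $\kappa\ge0$, its *Iitaka volume* is $\lim \kappa!\,h^0(\lfloor mD\rfloor)/m^\kappa$, taken over sufficiently divisible $m$.

**Theorem C.** Fix $d$ and a DCC set $\Gamma\subset[0,1]$. There are an integer $m$ and a DCC set $\Sigma$ with the following property. Let $(X,B)$ be a projective lc pair of dimension $d$, with coefficients in $\Gamma$ and $\kappa(K_X+B)\ge0$. Then $|\lfloor lm(K_X+B)\rfloor|$ defines the Iitaka fibration for every $l\ge1$, and the Iitaka volume of $K_X+B$ lies in $\Sigma$.

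The first assertion is the effective log Iitaka conjecture [CHL23, Conjecture 1.2], proved in [OAId] for finite rational $\Gamma$. The second contains Li's conjecture [Li24], proved in dimension at most three in [CHL24].

**Theorem D.** Fix $d$, $p$ and a DCC set $\Gamma\subset[0,1]\cap\mathbb Q$. Let $(X,\Delta)$ be a projective lc pair of dimension $d$ with coefficients in $\Gamma$. Let $M$ be nef and log big with respect to $(X,\Delta)$, with $pM$ Cartier and $K_X+\Delta+M$ pseudo-effective. Then both conclusions of Theorem C hold for $K_X+\Delta+M$, with $m$ and $\Sigma$ depending only on $d,p,\Gamma$.

Hashizume proved this for dlt pairs and left the lc case open [Has22, §1].

### 1.3. The two recent inputs

**(GM)** [OAIa, Theorem 11.1]. *Every projective lc pair with rational boundary and pseudo-effective log canonical divisor has a good minimal model.*

**(CH)** [OAIb, the character theorem described in §1.2]. *For all $c,p$ there is an integer $e(c,p)\ge1$ with the following property. Let $(F,B_F)$ be a projective klt pair of dimension at most $c$. Let $\theta$ be a rational $p$-canonical form with $\operatorname{div}\theta=-pB_F$. If a birational self-map of $F$ multiplies $\theta$ by $\lambda\in\mathbb C^*$, then $\lambda^{e(c,p)}=1$.*

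We quote these results from preprints and do not reprove them. Theorems A–D depend on them. Sections 3–5 do not use (GM), and they use (CH) only in dimension at most $c$. For $c\le2$, (CH) is due to Fujino and Jiang–Liu [Fuj00, JL]. So Proposition 5.2 for $c\le2$ holds in all dimensions independently of the 2026 preprints.

### 1.4. The method

One reduces to the case where $-(K_X+B)$ is semiample and defines $f:X\to Z$. The base $Z$ need not be of Fano type. The usual induction then calls for the effective adjunction conjecture of Prokhorov–Shokurov [PS09] and for gluing complements on a reducible boundary. We use neither.

Instead we work on the image $W\subset Z$ of one minimal stratum. We bound the index of $K_X+B$ over the generic point of $W$ (Theorem 3.2). We then prove adjunction to $W$ with bounded denominators, in any codimension (Theorem 4.1). This makes $W$ a generalized klt Fano variety, to which Birkar's theorem applies. The resulting complement lifts to $X$ in one step.

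The comparison of residues follows ideas of Fujino [Fuj00] and Kollár [Kol13], also used in [FFMP, OAIb]. The weight function is modelled on [MN15]. The rounding used in the lifting, and the reduction of coefficients in §6, follow [PS09, Bir19, HLS].

## 2. Conventions and standard results

A contraction is a projective morphism with $f_*\mathcal O=\mathcal O$. Generalized pairs are as in [BZ16]. A stratum $V$ of a dlt pair $(X,B)$ is normal. Adjunction gives a dlt pair $(V,B_V)$ whose strata are the strata of $(X,B)$ contained in $V$ [Kol13, §4.2].

**Forms.** A $p$-canonical form means a nonzero rational one. A divisorial valuation means $w=\lambda\operatorname{ord}_E$ with $\lambda\in\mathbb Q_{>0}$. For a $p$-canonical form $\theta$, put
$$a_\theta(w)=\lambda\bigl(1+\tfrac1p\operatorname{ord}_E\theta\bigr).$$
This is unchanged when $\theta$ is replaced by a power. By the ramification formula, it is also unchanged when $w$ is extended to a finite extension of the function field.

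If $H=\frac1p\operatorname{div}\theta+B$ is $\mathbb R$-Cartier, then the log discrepancy is
$$A_{X,B}(w)=a_\theta(w)-w(H).\tag{2.1}$$
Suppose also that $(X,B)$ is dlt, $p$ is even, and $V\not\subset\operatorname{Supp}H$ is a stratum. Then $\theta$ has a well-defined Poincaré residue $\theta_V$, and
$$\tfrac1p\operatorname{div}\theta_V+B_V=H|_V.\tag{2.2}$$

**Coefficients.** Put $\Phi_p=\{1-\frac{k}{pm}: k,m\in\mathbb Z,\ 0\le k\le p,\ m\ge1\}$. If $B$ has coefficients in $\Phi_p$, so does $B_V$.

Indeed, divisorial adjunction produces coefficients $1-(1-\sum b_i)/m$, where the $b_i$ are coefficients of $B$, possibly repeated, and $\sum b_i\le1$. An element of $\Phi_p$ outside $\frac1p\mathbb Z$ is at least $\frac12$. So either $\sum b_i=1$, or at most one $b_i$ lies outside $\frac1p\mathbb Z$. In both cases the result lies in $\Phi_p$.

We use the following theorems.

**(S1) Linking** [Kol13, 4.36 and 4.40]. Let $f:X\to Z$ be a contraction, $(X,B)$ dlt, $K_X+B\sim_{\mathbb Q,Z}0$, and $\eta\in Z$ any point. Consider the minimal strata among those whose image contains $\eta$. They all have the same image and dimension, and any two are joined by a chain of direct $\mathbb P^1$-links over $Z$.

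In a direct link, $V_1$ and $V_2$ are divisors in a stratum $R$ with the same image in $Z$. Moreover, $R$ is birational over $Z$ to a $\mathbb P^1$-bundle on which the horizontal part of the crepant boundary consists of the two sections $V_1,V_2$.

**(S2) Torsion-freeness and vanishing** [Fuj11, Theorem 6.3]. Let $g:Y\to Z$ be projective, with $Z$ projective over an affine variety. Let $(Y,\Theta)$ be log smooth with $\Theta$ a boundary. Let $L$ be Cartier, with $L-K_Y-\Theta$ $\mathbb Q$-linearly equivalent to the pullback of an ample $\mathbb Q$-divisor. Then $H^1(Z,g_*\mathcal O_Y(L))=0$. Also, every associated point of $R^1g_*\mathcal O_Y(L)$ is the generic point of the image of a stratum of $(Y,\Theta)$.

**(S3) Generalized Fano complements** [Bir19, Theorem 1.10 and 2.13]. Let $(W,B_W+\mathbf N)$ be a projective generalized klt pair of dimension at most $c$. Suppose $B_W$ has coefficients in $\Phi_q$, $q\mathbf N$ is b-Cartier, and $-(K_W+B_W+\mathbf N_W)$ is ample. Then there is $D_W\ge0$ such that $(W,B_W+D_W+\mathbf N)$ is generalized lc and $n(K_W+B_W+D_W+\mathbf N_W)\sim0$, where $n=n(c,q)$.

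Finally, (GM) implies its relative version in the usual way: compactify a log resolution and add the pullback of a sufficiently ample divisor from the base. Hence, for a $\mathbb Q$-factorial dlt pair with rational boundary, a relative MMP with scaling of an ample divisor ends with a good minimal model or a Mori fibre space [BCHM], [Bir12, Theorem 4.1]. Also, (GM) extends to real boundaries by [Has18] and Shokurov's polytope argument.

## 3. A local index theorem

Let $f:X\to Z$ be a contraction, $(X,B)$ a dlt pair, $p$ even, and $\theta$ a $p$-canonical form with $\operatorname{div}\theta=-pB$. Let $\eta$ be the generic point of the image of a stratum, and fix an algebraic closure $k$ of $\kappa(\eta)$.

Call $V$ *minimal over $\eta$* if it is minimal among the strata with image $\overline{\{\eta\}}$. A *source* of $\theta$ over $\eta$ is a pair $(E,\theta_V)$, where $V$ is minimal over $\eta$ and $E$ is a field factor of $\mathbb C(V)\otimes_{\kappa(\eta)}k$. An isomorphism of sources is a $k$-isomorphism of fields that identifies the forms exactly.

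**Lemma 3.1.**

1. All sources of $\theta$ over $\eta$ are isomorphic.
2. Their isomorphism class is unchanged if $X$ is replaced by a birational model $X'$, projective over $Z$, on which $\operatorname{div}\theta=-pB'$ with $(X',B')$ dlt.
3. Suppose the sources have transcendence degree at most $c$ over $k$. Let $\sigma$ be a $\mathbb C$-automorphism of $\mathbb C(X)$ that preserves $\mathcal O_{Z,\eta}$ and acts trivially on $\kappa(\eta)$. If $\sigma\theta=\lambda\theta$ with $\lambda\in\mathbb C^*$, then $\lambda^{e(c,p)}=1$.

*Proof.* (1) Passing to an étale neighbourhood of $\eta$ does not change the sources. So we may assume that the strata minimal over $\eta$ are geometrically irreducible over $\kappa(\eta)$.

By (S1), it suffices to treat a direct link $V_1,V_2\subset R$. Write $\mathbb C(R)=E_0(t)$, with $\kappa(\eta)\subset E_0$ and $V_1,V_2$ given by $t=0,\infty$. On $\mathbb P^1_{E_0}$, the form $\theta_R$ has divisor $-p(0)-p(\infty)$. Hence $\theta_R=\theta_0\otimes(dt/t)^p$ for a form $\theta_0$ on $E_0$. Since $p$ is even, both residues equal $\theta_0$.

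(2) Let $V\subset X$ be minimal over $\eta$, of codimension $r$. Let $w$ be a monomial valuation at its generic point, with $\mathbb Q$-linearly independent weights along the $r$ components of $\lfloor B\rfloor$ through it. It has rational rank $r$, residue field $\mathbb C(V)$, and log discrepancy zero.

The two pairs are crepant. So $w$ is also monomial at the generic point of a stratum $V'\subset X'$ with image $\overline{\{\eta\}}$, and $\operatorname{codim}V'\ge r$. By symmetry, the strata minimal over $\eta$ have the same dimension on both models. Thus $V'$ is minimal over $\eta$, has codimension $r$, and $\mathbb C(V')=\mathbb C(V)$.

On a common log resolution, the centre of $w$ is again a stratum of codimension $r$ with this function field. The boundary coordinates on $X$ and on $X'$ are, up to units, monomials in the boundary coordinates there. Both exponent matrices lie in $\mathrm{GL}_r(\mathbb Z)$, because each coordinate system gives a basis of the value group of $w$. The residues therefore differ by $(\pm1)^p=1$.

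(3) Transporting $X$ by $\sigma$ gives another dlt model over a neighbourhood of $\eta$. Since $\sigma$ is trivial on $\kappa(\eta)$, the sources of $\sigma\theta=\lambda\theta$ on this model are isomorphic to the sources of $\theta$ on $X$. By (1) and (2), we get $(E,\theta_V)\cong(E,\lambda\theta_V)$.

Now $E$ is the function field of a component $F$ of the geometric generic fibre of $V\to f(V)$. The induced pair $(F,B_F)$ is projective and klt, because $V$ is minimal over $\eta$. Dividing $\theta_V$ by a $p$-canonical form on $\kappa(\eta)$ gives a $p$-canonical form over $k$ with divisor $-pB_F$. Since $k\cong\mathbb C$ as abstract fields, (CH) applies. ∎

**Theorem 3.2.** Let $f:X\to Z$ be a contraction and $(X,B)$ a dlt pair with $K_X+B\sim_{\mathbb Q,Z}0$. Suppose $p$ is even and $pB$ is integral. Let $V$ be a stratum with $\dim V-\dim f(V)\le c$. Then
$$p\,e(c,p)\,(K_X+B)\sim0$$
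over a neighbourhood of the generic point $\eta$ of $f(V)$.

*Proof.* Let $m\ge1$ be least such that $mp(K_X+B)\sim0$ over a neighbourhood of $\eta$, and shrink $Z$ to that neighbourhood. Choose a $p$-canonical form $\theta_0$ and write
$$m(\operatorname{div}\theta_0+pB)=\operatorname{div}\varphi .$$
By minimality, adjoining $\varphi^{1/m}$ to $\mathbb C(X)$ gives an extension of degree $m$. Let $\widetilde X$ be the normalization of $X$ in it.

The $\mu_m$-cover $\widetilde X\to X$ is étale in codimension one, hence étale over the smooth locus. The pulled-back pair $(\widetilde X,\widetilde B)$ is lc, and its lc centres lie over those of $(X,B)$. So it is dlt. The form $\theta=\theta_0/\varphi^{1/m}$ has divisor $-p\widetilde B$, and $\mu_m$ acts on it by a faithful character.

Let $\widetilde X\to\widetilde Z\to Z$ be the Stein factorization. Choose $\tilde\eta\in\widetilde Z$ over $\eta$, and let $I\subset\mu_m$ be its inertia group. Some component of the preimage of $V$ is a stratum with image $\overline{\{\tilde\eta\}}$. Lemma 3.1(3) shows that $|I|$ divides $e(c,p)$.

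Since $\mu_m$ is abelian, $I$ is the inertia group at every point over $\eta$. Thus $\widetilde Z/I\to Z$ is a $\mu_m/I$-torsor near $\eta$. After shrinking $Z$, every character of $\mu_m/I$ is realized by a unit on $\widetilde Z/I$.

The form $\theta^{|I|}$ transforms by such a character, so $u\theta^{|I|}$ is invariant for a suitable unit $u$. It descends to a $p|I|$-canonical form on $X$ with divisor $-p|I|B$. ∎

## 4. Adjunction with bounded denominators

**Theorem 4.1.** For $c\ge0$ and even $p$, there is a multiple $q=q(c,p)$ of $p$ with the following property. In the setting of Theorem 3.2, suppose that $V$ is minimal over $\eta$. Put $W=f(V)$ and $K=\mathbb C(W)$, and fix a rational top-degree form $\omega$ on $W$.

After shrinking $Z$ around $\eta$, there is a $q$-canonical form $\theta$ with $\operatorname{div}\theta=-qB$ for which the following holds. For a divisorial valuation $v$ of $K$, define
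$$\operatorname{wt}(v)=\inf\{a_{\theta_V}(w): w\text{ divisorial on }\mathbb C(V),\ w|_K=v\},$$
$$\mathbf N(v)=\operatorname{wt}(v)-a_\omega(v).$$
Then there are a smooth projective model $W_1$ of $K$ and a nef $\mathbb Q$-divisor $N_1$ on it such that $qN_1$ is Cartier and $\mathbf N(v)=v(N_1)$ for all $v$.

Thus $\mathbf N$ is a b-nef b-divisor and $q\mathbf N$ is b-Cartier.

*Proof.* Put $q_0=p\,e(c,p)$ and $q=q_0\,e(c,q_0)$. Theorem 3.2 gives a $q_0$-canonical form $\theta$ with divisor $-q_0B$. We work with this form; the form in the statement is its $(q/q_0)$-th power.

The pair $(V,B_V)$ is klt over $\eta$. So for $v=\operatorname{ord}_P$, the infimum is attained at a component of the fibre over $P$ on a log resolution. In particular, it is rational.

*Step 1: Galois symmetry.* Let $K'$ be the algebraic closure of $K$ in $\mathbb C(V)$, and embed it in $\overline K$. For a finite Galois extension $L/K$ containing $K'$, put $E_L=\mathbb C(V)\otimes_{K'}L$. This is a field.

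For each $K$-embedding $\tau:K'\to\overline K$, Lemma 3.1(1) gives a $\overline K$-isomorphism
$$\mathbb C(V)\otimes_{K',\tau}\overline K\ \cong\ \mathbb C(V)\otimes_{K'}\overline K$$
preserving $\theta_V$. From now on, take $L$ large enough that these finitely many isomorphisms are defined over $L$. Composing $1\otimes\gamma$ with the appropriate one gives:

$(*)$ Every $\gamma\in\operatorname{Gal}(L/K)$ extends to an automorphism of $E_L$ that fixes $\theta_V$.

Define $\operatorname{wt}_L$ on divisorial valuations of $L$ using $E_L$ and $\theta_V$. Then $\operatorname{wt}(v)$ is the minimum of $\operatorname{wt}_L(v')$ over the extensions $v'$ of $v$. These extensions are Galois conjugate, so $(*)$ gives
$$\operatorname{wt}_L(v')=\operatorname{wt}(v'|_K).\tag{4.1}$$

*Step 2: nefness.* Choose a contraction of projective models of $L\subset E_L$, with sub-boundary $-\frac1{q_0}\operatorname{div}\theta_V$. Its generic fibre is crepant birational to $F=V_\eta\otimes_{K'}L$, which carries a klt pair with effective boundary. So it is a klt-trivial fibration, and its moduli b-divisor is $\operatorname{wt}_L-a_\omega$.

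By Ambro's theorem [Amb04, Theorem 0.2], this b-divisor is given by a nef $\mathbb Q$-divisor on some projective model of $L$. Choose a smooth projective model $W_1$ of $K$ whose normalization in $L$ dominates that model. Put $N_1=\sum_{P\subset W_1}\mathbf N(\operatorname{ord}_P)P$.

By (4.1), $N_1$ and Ambro's divisor have the same pullback to the normalization. Hence $N_1$ is nef and $\mathbf N(v)=v(N_1)$ for all $v$.

*Step 3: denominators.* It remains to show that $q\operatorname{wt}(v)\in\mathbb Z$ for $v=\operatorname{ord}_P$. Write $q_0\operatorname{wt}(v)=a/m$ with integers $a$ and $m\ge1$. Choose $x\in K$ with $v(x)=1$. Enlarge $L$ so that it contains $y=x^{1/m}$, and extend $v$ to a valuation $v'$ of $L$. By (4.1), the form
$$\theta'=y^{-a}\theta_V$$
has weight zero at $v'$.

We construct a dlt model for $\theta'$. Let $S$ be a smooth model of $L$ on which $v'$ is centred at a divisor $P'$. We shrink $S$ freely around the generic point $\xi$ of $P'$. Choose a contraction $h:Y\to S$ from a smooth model of $E_L$ such that:

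- the generic fibre of $h$ maps birationally onto $F$;
- $\operatorname{Supp}(\operatorname{div}\theta')\cup h^{-1}(P')$ is snc.

Let $\Delta_Y$ be the positive horizontal part of $-\frac1{q_0}\operatorname{div}\theta'$ plus the reduced fibre over $P'$. Put
$$Q=\tfrac1{q_0}\operatorname{div}\theta'+\Delta_Y .$$
Weight zero means that $Q\ge0$ and that some component $Y_0$ of the fibre is not in $\operatorname{Supp}Q$. The horizontal part of $Q$ is exceptional over $F$. Hence the generic fibre of $(Y,\Delta_Y)$ has a good minimal model of Kodaira dimension zero.

The pair $(Y,\Delta_Y-\epsilon h^*P')$ is klt for small rational $\epsilon>0$. A klt pair with a good minimal model over a dense open subset of the base has one over the whole base [HX13, Theorem 1.1]. So a $(K_Y+\Delta_Y)$-MMP over $S$ ends with a good dlt model $(Y',\Delta_{Y'})$.

The transform $Q'$ of $Q$ is effective and semiample over $S$, with Iitaka dimension zero on the generic fibre. It is therefore vertical, and by Zariski's lemma it is a multiple of the fibre over $P'$. The MMP contracts only components of $Q$, so $Y_0$ survives and $Q'=0$. Thus $\operatorname{div}\theta'=-q_0\Delta_{Y'}$, and $Y_0$ gives a stratum with image $P'$ and relative dimension at most $c$.

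The extension $K(y)/K$ is totally ramified at $v$. So the inertia group of $v'$ contains an element $\gamma$ with $\gamma(y)=\zeta y$, where $\zeta$ is a primitive $m$-th root of unity. Its extension given by $(*)$ multiplies $\theta'$ by $\zeta^{-a}$.

Apply Lemma 3.1(3) to $Y'\to S$ at $\xi$. It gives $m\mid a\,e(c,q_0)$, which says that $q\operatorname{wt}(v)\in\mathbb Z$. ∎

### 4.2. The adjunction formula

Now let $(X,B)$ be dlt with real coefficients and $K_X+B\sim_{\mathbb R,Z}0$. Suppose that $W$ is projective and that the hypotheses of Theorem 4.1 hold over a neighbourhood of $\eta$. (Where $B$ is rational, relative $\mathbb R$-linear triviality implies relative $\mathbb Q$-linear triviality, by linear algebra.) Then
$$\tfrac1q\operatorname{div}\theta+B=f^*G\tag{4.2}$$
for an $\mathbb R$-Cartier divisor $G$ on $Z$ that vanishes near $\eta$.

To see this, write the left side as a pullback plus $\sum r_i\operatorname{div}\varphi_i$, with the $r_i$ linearly independent over $\mathbb Q$. The left side is vertical, so each $\operatorname{div}\varphi_i$ is vertical. Hence $\varphi_i\in\mathbb C(Z)$. If $B$ is rational, then $G$ is a $\mathbb Q$-Cartier $\mathbb Q$-divisor.

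From now on, divisors on $W$ are taken on its normalization. By (2.1) and (2.2),
$$t(v):=\operatorname{wt}(v)-v(G|_W)=\min\{A_{V,B_V}(w):w|_K=v\}\ge0.\tag{4.3}$$
For a prime divisor $P$ on $W$, the number $t_P=t(\operatorname{ord}_P)\le1$ is the lc threshold of the pullback of $P$ on $(V,B_V)$ over the generic point of $P$.

Put $K_W=\operatorname{div}\omega$ and $B_W=\sum(1-t_P)P$. Comparing coefficients gives
$$G|_W=K_W+B_W+\mathbf N_W .\tag{4.4}$$
The same computation on higher models shows that $(W,B_W+\mathbf N)$ is a generalized lc pair with log discrepancy function $t$.

## 5. The semiample case

In this section $U$ is affine and $z\in U$ is closed.

**Lemma 5.1.** Let $(X,\Theta)$ be dlt with rational boundary. Let $f:X\to Z$ be a contraction over $U$, with $Z$ projective over $U$ and $-(K_X+\Theta)\sim_{\mathbb Q}f^*A$ for an ample $\mathbb Q$-divisor $A$. Let $V\subset\pi^{-1}(z)$ be a minimal stratum. Then every stratum $C$ meeting $\pi^{-1}(z)$ satisfies $f(C)\supset f(V)$.

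*Proof.* Choose $m\ge1$ with $mA$ Cartier, and put
$$\widehat X=\operatorname{Spec}_X\bigoplus_{j\ge0}f^*\mathcal O_Z(jmA),\qquad \widehat Z=\operatorname{Spec}\bigoplus_{j\ge0}H^0(Z,jmA).$$
The natural map $\widehat X\to\widehat Z$ is a contraction. Let $\rho:\widehat X\to X$ be the projection and $X_0$ the zero section. Then $K_{\widehat X}+X_0\sim\rho^*K_X$ and $X_0\sim-m\rho^*f^*A$.

So the pair $\bigl(\widehat X,\rho^*\Theta+(1-\frac1m)X_0\bigr)$ is dlt, with $\mathbb Q$-linearly trivial log canonical divisor. Its strata are the preimages of the strata of $(X,\Theta)$.

The images of $\rho^{-1}(C)$ and $\rho^{-1}(V)$ are the cones over $f(C)$ and $f(V)$. Both contain the vertex over $z$, and $\rho^{-1}(V)$ is a minimal stratum. By (S1), the first cone contains the second. ∎

**Proposition 5.2.** Let $(X,B)$ be dlt, with $pB$ integral and $-(K_X+B)$ semiample over $U$. Suppose some stratum $V\subset\pi^{-1}(z)$ has dimension at most $c$. Then $(X,B)$ has an $n$-complement $B^+\ge B$ over $z$, with $n=n(c,p)$.

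*Proof.* We may assume that $p$ is even and $V$ is a minimal stratum. Then $(V,B_V)$ is projective and klt. Let $f:X\to Z$ be the contraction defined by $-(K_X+B)$, and let $\eta$ be the generic point of $W=f(V)$.

Apply §4.2, and write $K_X$ for the $\mathbb Q$-divisor $\frac1q\operatorname{div}\theta$. Then $K_X+B=f^*G$, where $-G$ is ample and $G$ vanishes near $\eta$.

*Step 1: a complement on $W$.* By (4.3), the pair $(W,B_W+\mathbf N)$ is generalized klt. We check that $B_W$ has coefficients in $\Phi_q$.

Given a prime divisor $P$ on $W$, choose a prime divisor $E\subset V$ dominating it. Let $l$ be its multiplicity in the pullback of $P$, and let $b$ be its coefficient in $B_V$. By (2.2),
$$l\,t_P=l\operatorname{wt}(\operatorname{ord}_P)-\tfrac1q\operatorname{ord}_E\theta_V-b .$$
We have $q\operatorname{wt}(\operatorname{ord}_P)\in\mathbb Z$ and $l\,t_P\le1-b$. So $l\,t_P=1-b-j/q$ for an integer $j\ge0$. Since $b\in\Phi_q$, we may write $1-b=k/(qm)$ with $0\le k\le q$. Then $t_P=(k-jm)/(qml)$, so $1-t_P\in\Phi_q$.

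By (S3) and (4.4), there are $D_W\ge0$, a function $\varphi\in\mathbb C(W)^*$, and a multiple $n=n(c,p)$ of $q$ such that
$$\operatorname{div}\varphi=n(G|_W+D_W)$$
and $t(v)\ge v(D_W)$ for all divisorial $v$.

A divisorial valuation of $\mathbb C(V)$ restricts to a trivial or divisorial valuation of $\mathbb C(W)$. Hence (4.3) shows that
$$(V,\,B_V+f^*D_W)\text{ is lc.}\tag{5.1}$$

*Step 2: extension.* We find $\psi\in\mathcal O_{Z,\eta}$ with $\psi|_W=\varphi$ and $\operatorname{div}\psi\ge nG$ on $Z$. If $W=Z$, take $\psi=\varphi$. So assume $W\ne Z$.

Take a log resolution $\mu:Y\to X$, and put $g=f\mu$. Write $K_Y=\frac1q\operatorname{div}\theta$ and $K_Y+B_Y=g^*G$. We may assume that $g^{-1}(W)$ is a divisor whose union with $\operatorname{Supp}B_Y$ is snc. Write
$$B_Y=T+S+C,$$
where $C$ has coefficients less than $1$, the divisor $T+S$ is reduced, and $T$ consists of those components of $T+S$ that map into $W$.

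By the snc condition, a stratum of $T+S$ that maps into $W$ lies in $T$. Thus $T\neq0$, and no stratum of $(Y,S)$ maps into $W$. By Lemma 5.1, every component of $T$, and every component of an intersection of such components, dominates $W$.

Define the integral divisor
$$L=-nK_Y-n(T+S)-\lfloor(n+1)C\rfloor=-ng^*G+R,$$
where $R=nC-\lfloor(n+1)C\rfloor$. All coefficients of $R$ are greater than $-1$. Also $\mu_*R=0$, because $nB$ is integral and effective. We have
$$L-T=K_Y+S+\{(n+1)C\}-(n+1)g^*G .$$

By (S2), $R^1g_*\mathcal O_Y(L-T)$ has no nonzero subsheaf supported in $W$. So $g_*\mathcal O_Y(L)\to g_*\mathcal O_T(L)$ is surjective. By (S2) again, $H^1(Z,g_*\mathcal O_Y(L-T))=0$. Therefore
$$H^0(Y,L)\longrightarrow H^0(T,L|_T)\quad\text{is surjective.}\tag{5.2}$$

Lift $\varphi$ to a unit of $\mathcal O_{Z,\eta}$ and pull it back to $T$. This gives a rational section of $\mathcal O_T(L)$. It is regular at the generic points of the components of $T$ and of their pairwise intersections, since these points lie over $\eta$ and outside $\operatorname{Supp}L$. On a component $T_i$, its divisor is
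$$(g|_{T_i})^*(nD_W)+R|_{T_i}.$$
This divisor is integral and has coefficients greater than $-1$, so it is effective. The section is thus regular in codimension one on $T$. Since $T$ is $S_2$, it is regular everywhere.

By (5.2), it lifts to a rational function $\psi$ with $\operatorname{div}\psi+L\ge0$. Pushing forward gives $\operatorname{div}\psi\ge nf^*G$ on $X$. So $\psi$ is regular on the generic fibre of $f$. Hence $\psi\in\mathbb C(Z)$ and $\operatorname{div}\psi\ge nG$ on $Z$. In particular $\psi$ is regular at $\eta$, and $\psi|_W=\varphi$ because $T$ dominates $W$.

*Step 3: log canonicity.* Put $D_Z=\frac1n\operatorname{div}\psi-G\ge0$ and $D=f^*D_Z$. Then
$$n(K_X+B+D)\sim0,\qquad W\not\subset\operatorname{Supp}D_Z,\qquad D_Z|_W=D_W .$$

Suppose that the lc threshold $s$ of $D$ with respect to $(X,B)$ over $z$ is less than $1$. Shrink $U$ so that $(X,B+sD)$ is lc. This pair has an lc centre that lies in $\operatorname{Supp}D$ and meets $\pi^{-1}(z)$.

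Take a dlt model of $(X,B+sD)$ that is an isomorphism over the generic point of $V$. This is possible because the pair is snc there. By (5.1) and $s<1$, the pair $(V,B_V+sD|_V)$ is klt. So the transform of $V$ is a minimal stratum of the dlt model. Also
$$-(K_X+B+sD)\sim_{\mathbb Q}(1-s)f^*(-G).$$
Lemma 5.1, applied on the dlt model, now gives $W\subset\operatorname{Supp}D_Z$. This is a contradiction.

Hence $B^+=B+D$ is the required complement. ∎

## 6. Proofs of Theorems A and B

We shrink $U$ around $z$ whenever needed. We may assume that $z$ is closed. Otherwise, replace it by a closed point of $\overline{\{z\}}$ in the open set over which the given $\mathbb R$-complement exists.

**Lemma 6.1.** Let $(X,\Delta)$ be $\mathbb Q$-factorial dlt and projective over $U$, with $K_X+\Delta\sim_{\mathbb R}0$. Let $\Theta$ be a rational boundary with $\lfloor\Delta\rfloor\le\Theta$ and $\operatorname{Supp}\Theta\subset\operatorname{Supp}\Delta$.

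1. There is a $-(K_X+\Theta)$-MMP $X\dashrightarrow X'$ over $U$. It ends with a Mori fibre space or with $-(K_{X'}+\Theta')$ semiample over $U$.
2. Every $\mathbb R$-complement or $n$-complement $\Theta'^+\ge\Theta'$ on $X'$ induces a crepant one $\Theta^+\ge\Theta$ on $X$.
3. If $\Theta\le\Delta$, the semiample case occurs and $(X',\Theta')$ is dlt. Every stratum of $(X,\Delta)$ maps birationally onto a stratum of $(X',\Theta')$.

*Proof.* Write $K_X+\Delta$ as a real combination of principal divisors. Approximating by rational solutions of the resulting linear conditions, we may assume that $\Delta$ is rational. This preserves its support, its integral part, the dlt property, and the inequality $\Theta\le\Delta$ when it holds.

For small rational $\epsilon>0$, the boundary $\Delta_\epsilon=\Delta+\epsilon(\Delta-\Theta)$ is dlt, and
$$K_X+\Delta_\epsilon\sim_{\mathbb Q}-\epsilon(K_X+\Theta).$$
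So (1) follows from (GM).

On a common resolution, the pullback of $K_X+\Theta$ is at most that of $K_{X'}+\Theta'$. This gives (2).

In case (3), we have $-(K_X+\Theta)\sim_{\mathbb Q}\Delta-\Theta\ge0$, so no Mori fibre space occurs. Since $\Theta'\le\Delta'\le\Delta'_\epsilon$, all three pairs are dlt, and they have the same strata.

An lc place of $(X,\Delta)$ is one of $(X',\Delta')$ by crepancy. Hence it is an lc place of both $(X,\Delta_\epsilon)$ and $(X',\Delta'_\epsilon)$. Its log discrepancy does not increase, so the MMP is an isomorphism at the generic point of its centre. ∎

**Proof of Theorem B.** Replace $(X,\Delta)$ by the given dlt model. Replace $B$ by the coefficientwise maximum of its strict transform and $\lfloor\Delta\rfloor$. Then $pB$ is still integral, and complements push forward to the original variety.

Apply Lemma 6.1 with $\Theta=B$, and then Proposition 5.2 on $X'$. By Lemma 6.1(2), we obtain an $n(c,p)$-complement $B^+\ge B\ge\lfloor\Delta\rfloor$. Since $(X,\Delta)$ is dlt, its lc places are those of $(X,\lfloor\Delta\rfloor)$. They are therefore lc places of $(X,B^+)$. ∎

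**Corollary 6.2.** If $\dim X=d$, $pB$ is integral, and $(X,B)$ has an $\mathbb R$-complement over $z$, then it has an $n(d,p)$-complement $B^+\ge B$ over $z$.

*Proof.* Let $\Delta$ be an $\mathbb R$-complement. If $U$ is a point, $\Delta$ has coregularity at most $d$. Otherwise, let $t$ be the lc threshold of $\mathfrak m_z\mathcal O_X$ with respect to $(X,\Delta)$. Add $\frac ts\sum_{i=1}^s\pi^*H_i$ to $\Delta$, where $s>t$ and the $H_i$ are cut out by general combinations of generators of $\mathfrak m_z$.

The result is an $\mathbb R$-complement with an lc centre inside $\pi^{-1}(z)$. It has coregularity at most $d$, so Theorem B applies. ∎

To pass to DCC coefficients, assume $0,1\in\Gamma$. Call a function $g:\Gamma\to[0,1]$ *safe* if it fixes $0$ and $1$ and satisfies the following condition. Whenever $(Y,\sum b_iB_i)$ is lc of dimension at most $d+1$, with $b_i\in\Gamma$ and the $B_i$ reduced $\mathbb Q$-Cartier divisors without common components, the pair $(Y,\sum g(b_i)B_i)$ is lc.

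**Lemma 6.3.** Let $g$ be safe and rational-valued. Suppose $\dim X=d$, $B$ has coefficients in $\Gamma$, and $(X,B)$ has an $\mathbb R$-complement $\Delta$ over $z$. Then $(X,g(B))$ has an $\mathbb R$-complement over $z$.

*Proof.* As in the proof of Theorem B, we may assume that $(X,\Delta)$ is $\mathbb Q$-factorial dlt and $\lfloor\Delta\rfloor\le B$. Run the MMP of Lemma 6.1 for $\Theta=g(B)$. The pair $(X',\Delta')$ is lc by crepancy. Hence $(X',B')$ is lc, and so is $(X',\Theta')$ because $g$ is safe.

Suppose the MMP ends with a Mori fibre space, with general fibre $F$. The restriction to $F$ of each divisor on $X'$ is $\mathbb Q$-linearly proportional to a fixed ample Cartier divisor $H$. Moreover, $-(K_F+B'|_F)$ is nef and $K_F+\Theta'|_F$ is ample.

Consider the affine cone over $(F,H)$. The cones over the restricted components of $B'$ are $\mathbb Q$-Cartier. If $(F,D)$ is lc and $K_F+D\sim_{\mathbb R}-rH$, then the cone over $(F,D)$ is lc exactly when $r\ge0$ [Kol13, Lemma 3.1]. So the cone over $(F,B'|_F)$ is lc, while the cone over $(F,\Theta'|_F)$ is not. This contradicts the safety of $g$.

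Therefore $-(K_{X'}+\Theta')$ is semiample over $U$. A general member of its $\mathbb Q$-linear system gives an $\mathbb R$-complement of $(X',\Theta')$. Now apply Lemma 6.1(2). ∎

**Proof of Theorem A.**

*Rounding up.* Let $\Lambda$ be the set of lc thresholds of reduced $\mathbb Q$-Cartier divisors on lc pairs of dimension at most $d+1$ with coefficients in $\overline\Gamma$. It satisfies the ACC [HMX14, Theorem 1.1].

For each $\beta\in\overline\Gamma$, choose $\epsilon_\beta>0$ such that $(\beta-\epsilon_\beta,\beta)$ misses $\Lambda$ and $(\beta,\beta+\epsilon_\beta)$ misses $\overline\Gamma$. By compactness, finitely many of the intervals $(\beta-\epsilon_\beta,\beta]$ cover $\overline\Gamma$.

Let $g_0$ fix $0$ and $1$, and send every other $b\in\Gamma$ to the right endpoint of one of these intervals that contains it. Then $g_0(b)\ge b$, and $g_0$ has finite image $\{\beta_1,\dots,\beta_k\}\subset\overline\Gamma$. It is safe: when the coefficients are raised one at a time, no lc threshold can lie in $[b,g_0(b))$.

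If $\overline\Gamma\subset\mathbb Q$, then Lemma 6.3 and Corollary 6.2 finish the proof, with $B^+\ge g_0(B)\ge B$.

*Real coefficients.* Put $\beta=(\beta_1,\dots,\beta_k)$. We use the uniform rational polytope theorem [HLS, Theorem 5.6]. It gives a neighbourhood of $\beta$ in the smallest rational affine subspace containing $\beta$, depending only on $d$ and $\beta$, such that $\beta_j\mapsto v_j$ is safe for every $v$ in this neighbourhood.

Choose rational points $v^1,\dots,v^s$ in it with $\beta=\sum a_iv^i$, $a_i>0$ and $\sum a_i=1$. Write $g_0(B)=\sum\beta_jB_j$. Compositions of safe functions are safe. So, by Lemma 6.3 and Corollary 6.2, there are $n_0=n_0(d,\Gamma)$ and $n_0$-complements $\Delta_i\ge\sum_jv^i_jB_j$.

Choose $\delta>0$ with $s\delta<1$ and $n_0s\delta<1-\beta_j$ for every $\beta_j<1$. By Dirichlet's theorem, there are integers $m\ge1$ and $m_i\ge0$ with $|ma_i-m_i|<\delta$. Then $\sum m_i=m$. Put
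$$n=mn_0,\qquad B^+=\sum_i\frac{m_i}m\Delta_i .$$
The pair $(X,B^+)$ is lc, $n(K_X+B^+)\sim0$, and $n$ depends only on $d$ and $\Gamma$.

Let $b^+$ be the coefficient in $B^+$ of a component of $B_j$. If $\beta_j=1$, then every $v^i_j$ equals $1$, so $b^+=1$. If $\beta_j<1$, then
$$nb^+\ge n\beta_j-n_0s\delta>(n+1)\beta_j-1 .$$
Since $nb^+$ is an integer, $nb^+\ge\lfloor(n+1)\beta_j\rfloor$. As $B\le g_0(B)$, the divisor $B^+$ is an $n$-complement of $(X,B)$. ∎

## 7. Iitaka fibrations

We use the following results of Birkar–Zhang [BZ16, Theorem 1.3] and Birkar [Bir21, Theorem 1.3].

**(S4)** Consider projective generalized lc pairs $(Z,B_Z+\mathbf N)$ of bounded dimension. Assume that the coefficients of $B_Z$ lie in a fixed DCC set, that $q\mathbf N$ is b-Cartier for a fixed $q$, and that $G=K_Z+B_Z+\mathbf N_Z$ is big. Then $|\lfloor mG\rfloor|$ is birational for every $m$ divisible by a fixed integer, and $\operatorname{vol}(G)$ lies in a fixed DCC set.

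**Proof of Theorem C.** Add $1$ to $\Gamma$, and replace $(X,B)$ by a good dlt minimal model. This does not change the spaces $H^0(\lfloor m(K_X+B)\rfloor)$. Let $f:X\to Z$ be the contraction defined by $K_X+B$, with general fibre $F$.

Some $\lfloor m(K_X+B)\rfloor$ has a nonzero section, and $K_F+B_F\equiv0$. Hence $\{mB_F\}=0$, so the horizontal coefficients of $B$ are rational. By the global ACC [HMX14, Theorem 1.5], they lie in a finite set depending only on $d$ and $\Gamma$.

Apply §4.2 with $c=d$, $W=Z$, and $V$ a minimal stratum among those dominating $Z$. We obtain a bounded $q$ and a generalized lc pair with ample log canonical divisor $G=K_Z+B_Z+\mathbf N_Z$. By (4.2),
$$H^0(X,\lfloor m(K_X+B)\rfloor)=H^0(Z,\lfloor mG\rfloor)\qquad\text{whenever } q\mid m .$$

The coefficients of $B_V$ lie in a fixed DCC set. By the ACC for lc thresholds, so do the coefficients $1-t_P$ of $B_Z$. Now apply (S4). ∎

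**Proof of Theorem D.** By [Has22, Theorem 1.1], an MMP $X\dashrightarrow X'$ makes $K_{X'}+\Delta'+M'$ semiample. Let $h:X'\to Z$ be the associated contraction.

Regard $X'$ as a generalized lc pair with nef part given by $M$. By a *centre* we mean $X'$ itself or a generalized lc centre. The MMP is an isomorphism at the generic point of every centre. So $M$ descends there, and it restricts to a b-nef and b-big b-divisor on each centre. By [BZ16, Theorem 1.6], the horizontal coefficients of $\Delta'$ lie in a fixed finite set.

*Step 1: uniqueness of the minimal centre.* Let $\widetilde F$ be a general fibre of $h$, or a connected normal finite cover of one that is étale in codimension one. We claim that the induced generalized pair on $\widetilde F$ has a unique minimal centre.

On a generalized dlt model, the minimal strata are $\mathbb P^1$-linked. This is the analogue of (S1) for generalized pairs [FS23, Theorem 1.4]. In a direct link $V_1,V_2\subset R$, the nef part has degree zero on the general $\mathbb P^1$. It is also the pullback of a b-big b-divisor on the image of $R$ in $\widetilde F$. So these curves are contracted in $\widetilde F$, and $V_1,V_2$ have the same image. This proves the claim.

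Let $W$ be minimal among the centres dominating $Z$, with generic point $\eta$. By the claim, the general fibre of $W\to Z$ is irreducible. So the map from the normalization of $W$ to $Z$ is a contraction.

*Step 2: adjunction to $W$.* Take a generalized dlt model $Y\to X'$ and a stratum $V\subset Y$ minimal over $\eta$. Near $\eta$ this is an ordinary dlt model. Its coefficients there have bounded denominators, because every component of $\Delta'$ through $\eta$ is horizontal.

Theorem 4.1, applied to $Y\to X'$ near $\eta$, gives a bounded $q$, a form $\theta$, and a b-nef $\mathbf N$ on $W$ with $q\mathbf N$ b-Cartier. Move $pM$ in its linear equivalence class away from $\eta$, and put
$$D=\tfrac1q\operatorname{div}\theta+\Delta'+M'.$$
This divisor vanishes near $\eta$. The computation of §4.2 writes $D|_W$ as the log canonical divisor of a generalized lc pair with nef part $\mathbf N+M|_W$. Its log discrepancy at $v$ is
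$$\operatorname{wt}(v)+v(M|_W)-v(D|_W).$$
This is the minimum of the generalized log discrepancies on $V$ of the valuations extending $v$.

Consequently the boundary on $W$ has coefficients in a fixed rational DCC set, by adjunction and the ACC for generalized lc thresholds [BZ16, Proposition 4.9 and Theorem 1.5]. By the minimality of $W$, no generalized lc centre of this pair dominates $Z$. Its nef part is b-big and has bounded b-Cartier index.

These are the hypotheses of [Has22, Theorem 4.4]. That theorem gives a bounded $n$ and a generalized lc pair on $Z$, with coefficients in a fixed DCC set and nef part of bounded b-Cartier index, whose log canonical divisor $G$ satisfies
$$nD|_W\sim n\,(h^*G)|_W .$$
Replace $n$ by a bounded multiple so that the horizontal part of $nD$ is integral.

*Step 3: return to $X'$.* The divisor $D$ is $\mathbb Q$-linearly the pullback of an ample divisor on $Z$. Restricting to $W$ shows that $G$ is ample and $D\sim_{\mathbb Q}h^*G$. Write
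$$n(D-h^*G)=\tfrac1k\operatorname{div}\varphi .$$
Then $\varphi$ is a unit at $\eta$. By Step 2 and the projectivity of $W$, the function $\varphi|_W$ is a $k$-th power.

Let $\widetilde X$ be the normalization of $X'$ in the field $\mathbb C(X')(\varphi^{1/k})$, and let $r$ be its degree over $X'$. This cover is étale in codimension one over the generic point of $Z$, and it splits completely over $\eta$.

The algebraic closure of $\mathbb C(Z)$ in $\mathbb C(\widetilde X)$ therefore embeds in $\mathbb C(W)$, so it equals $\mathbb C(Z)$. Thus a general fibre of $\widetilde X\to Z$ is connected. It has $r$ distinct minimal centres, lying over $W$. By Step 1, $r=1$.

So $\varphi$ is a $k$-th power, and $nD\sim nh^*G$. For every $m$ divisible by $npq$, we obtain
$$H^0(X,\lfloor m(K_X+\Delta+M)\rfloor)=H^0(Z,\lfloor mG\rfloor).$$
Now (S4) finishes the proof. ∎
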